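\documentclass[12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}
\usepackage[all]{xy}

\newcommand{\BC}{\mathbb{C}} \newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}} \newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}} \newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}} \newcommand{\CP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}} \newcommand{\fq}{\mathfrak{q}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Fr}{\mathrm{Fr}} \newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}} \newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}} \newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Tr}{\mathrm{Tr}} \newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\loc}{loc} \DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord} \DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\font\cyr=wncyr10
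\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\ov}{\overline} \newcommand{\ra}{\rightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section] \newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma} \newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Heegner points over dihedral fields of prescribed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\BQ$ be an elliptic curve, of any rank, with a prime of multiplicative reduction, and let $K$ be an imaginary quadratic field of discriminant $<-4$ satisfying the Heegner hypothesis. We prove that, for all but finitely many $n$, there are infinitely many ring class characters $\chi$ of order $n$ such that $L(E/K,\chi,s)$ has a simple zero at $s=1$. Hence $E$ gains rank in infinitely many dihedral fields of degree $2n$. The main step shows that a nonzero Kolyvagin class modulo any power of $p$ yields a Heegner point of infinite order over an extension of exponent dividing $p$.
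\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For $n\geq 3$, a Galois extension $M/\BQ$ is called a $D_n$-field if its group is dihedral of order $2n$. We say that an elliptic curve $E/\BQ$ \emph{gains rank} in $M$ if a faithful irreducible representation of $\Gal(M/\BQ)$ occurs in $E(M)\otimes\BC$. Let $N$ be the conductor of $E$. Throughout, $K$ is an imaginary quadratic field of discriminant $D<-4$ in which every prime dividing $N$ splits. A ring class character $\chi$ of $K$ of order $n$ cuts out a $D_n$-field $M_\chi$. If $\chi$ has conductor prime to $N$, then $L(E/K,\chi,s)$ has sign $-1$, and the Birch and Swinnerton-Dyer (BSD) conjecture predicts that $E$ gains rank in $M_\chi$. The problem is to prove, for a given $E$ and a given $n$, that such fields exist and that the zero is simple infinitely often.

Several neighbouring results are known. Lemke Oliver and Thorne \cite{LT} and Im and K\"onig \cite{IK} obtained rank growth for symmetric and alternating groups by geometric constructions. Mazur and Rubin \cite{MR07} proved that Selmer ranks grow in dihedral extensions. Cornut and Vatsal \cite{Co,CV} proved nonvanishing for characters of large $p$-power conductor. The horizontal results of Michel and Venkatesh \cite{MV} and of Burungale and Tian \cite{BT} do not fix the order of the character. For Dirichlet twists of fixed order $n$, Kriz and Nordentoft \cite{KN}, extending \cite{FKK}, proved nonvanishing for every non-CM curve and a set of $n$ of density one. For odd $n$ their results require either $L(E,1)\neq0$ or a Kurihara number which is nonzero modulo a prime factor of $n$. They announce analogous results for ring class characters as forthcoming work, which we have not seen.

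We treat all sufficiently large orders, with no restriction on the rank. Our main result is the following.

\begin{thm}\label{main}
Suppose $E$ has a prime of multiplicative reduction, and fix $K$ as above. For all but finitely many $n$, there are infinitely many ring class characters $\chi$ of $K$ of order $n$ such that:
\begin{itemize}
\item[1.] $L(E/K,\chi,s)$ has a simple zero at $s=1$;
\item[2.] the $\chi$-eigenspace of $E(M_\chi)\otimes\BC$ has dimension $1$;
\item[3.] the $\chi$-eigenspace of $\Sha(E/M_\chi)\otimes\BZ[\chi]$ is finite.
\end{itemize}
In particular, for these $n$ the curve $E$ gains rank in infinitely many $D_n$-fields.
\end{thm}

We give no bound for the finite exceptional set. For curves without a multiplicative prime we reach only a set of $n$ of density one.

\begin{thm}\label{all}
Let $E/\BQ$ be any elliptic curve, with or without CM. Suppose $n$ is divisible by a prime $p\geq5$ of good ordinary reduction such that $E[p]$ is irreducible. Then, for a suitable $K$, there are infinitely many ring class characters $\chi$ of order $n$ such that $L(E/K,\chi,s)$ has a simple zero at $s=1$ and $E$ gains rank in $M_\chi$.
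\end{thm}

Both statements are invariant under isogeny, so we fix an optimal parametrization $\varphi:X_0(N)\ra E$ with $\varphi(\infty)=0$. Let $\CO_c$ be the order of conductor $c$ in $K$ and $K[c]$ its ring class field. A \emph{CM point of conductor $c$} is a point $x\in X_0(N)(K[c])$ given by a cyclic isogeny $A\ra A'$ with $\mathrm{End}(A)\cap\mathrm{End}(A')=\CO_c$. We call a ring class character $\chi$ \emph{active} if, for some $c$, it factors through $\Gal(K[c]/K)$ and
\[P(x,\chi)=\sum_{\sigma\in\Gal(K[c]/K)}\chi(\sigma)^{-1}\,\sigma\varphi(x)\neq0\quad\textrm{in }E(K[c])\otimes\BC\]
for some CM point $x$ of conductor $c$. By the Gross--Zagier formula and the Euler system method (Theorem \ref{GZK}), our task is to find active characters of order $n$.

When $E$ has rank at least $2$, the trivial character is not active and gives no starting point. We start instead from Kolyvagin's classes $\kappa_m\in H^1(K,E[p^k])$, recalled in \S\ref{classes}. \emph{Kolyvagin's conjecture at $p$} \cite{Ko} asserts that $\kappa_m\neq0$ for some $k$ and some $m$. The main new step is as follows.

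\begin{thm}\label{descent}
Let $p\nmid D$ be an odd prime such that $E[p]$ is irreducible. If Kolyvagin's conjecture holds at $p$, then there is an active character $\chi$ with $\chi^p=1$.
\end{thm}

The point is that $k$ is arbitrary. A class modulo $p^k$ is built from layers of degree $p^k$, and all classes modulo $p$ may vanish, as happens when $p$ divides a Tamagawa number \cite{Je}. The cases of Kolyvagin's conjecture that we use, from the preprints \cite{Sw} and \cite{BCGS}, give no control on $k$. They are stated in Theorem \ref{known}.

To prove Theorem \ref{descent}, we refine $\kappa_{mb}$ to a class $\kappa_m(b)$ over an elementary abelian $p$-extension $L_b/K$. The reduction of Heegner points at totally ramified inert primes relates these classes to one another. If a certain Selmer group attached to $b$ has dimension at most $1$, these relations reach the trace of a Heegner point to $L_b$ (Proposition \ref{rigid}). Otherwise we find $2k-1$ primes such that every product of an odd number of them shrinks the Selmer group in a suitable sense (Proposition \ref{design}). A degree argument shows that the nonvanishing survives for one of these products. In the final section we pass from order $p$ to order $n$, and apply the result to the BSD conjecture over fields of prime degree.

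We write $a_q$ for the Fourier coefficients of $E$, $\rho_\ell$ for its $\ell$-adic representation, $h$ for the class number of $K$, $\tau$ for a complex conjugation, and $V^\pm$ for the eigenspaces of $\tau$ on $V$. For coprime squarefree products $m,b$ of suitable inert primes, we use the following fields, where $G_q=\Gal(K[q]/K[1])$:
\[\xymatrix{&K[mb]\ar@{-}[d]^{\ \prod_{q\mid m}G_q\times\prod_{q\mid b}G_q^p}&\\
&K[1]L_b\ar@{-}[dl]\ar@{-}[dr]^{h}&\\
K[1]\ar@{-}[dr]_{h}&&L_b\ar@{-}[dl]^{\ \Gamma_b\simeq\prod_{q\mid b}\BZ/p\BZ}\\
&K.&}\]

\section{Selmer Groups}
In this section and the next, $p\nmid D$ is an odd prime such that $E[p]$ is irreducible, and $k\geq1$ is a fixed integer.

\subsection{Auxiliary primes}
Since $D$ is prime to $Np$, the field $K$ is not contained in $\BQ(E[p^\infty])$. Hence $G_K$ and $G_\BQ$ have the same image $G\subset\GL_2(\BF_p)$ on $E[p]$.

\begin{lem}\label{image}
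\begin{itemize}
\item[1.] The group $G$ is absolutely irreducible, and $E(K[c])[p]=0$ for all $c$.
\item[2.] It contains an element $\neq1$ of determinant $1$ and of order prime to $p$.
\item[3.] It contains a scalar $\neq1$.
\end{itemize}
\end{lem}
\begin{proof}
The eigenlines of $\tau$ are rational, so irreducibility implies absolute irreducibility. In particular $G$ is not abelian. If $E(K[c])[p]\neq0$, then $E[p]\subset E(K[c])$ and $G$ would be abelian. This proves the first assertion.

Put $H=G\cap\SL_2(\BF_p)$, which is nontrivial. If $p$ divides $|G|$, then $H=\SL_2(\BF_p)$ by \cite[Proposition 15]{Se}. If $|H|$ is even, then $-1\in H$, which gives both remaining assertions. So we may assume that $|H|$ is prime to $2p$. Then $p\geq5$ and the second assertion is clear. A group of odd order prime to $p$ has no absolutely irreducible representation of degree $2$. Hence the centralizer of $H$ is a Cartan subgroup $C$, and $G\cap C$ has index $2$ in $G$. For $x\in G\cap C$ and $y\in G\setminus C$, the element $xyxy^{-1}$ is the scalar $\det x$. Finally $\det(G\cap C)$ has index at most $2$ in $\BF_p^\times$, so it is nontrivial.
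\end{proof}

Let $\CP$ be the set of primes $q\nmid Np$, inert in $K$, with $p^k\mid q+1$ and $p^k\mid a_q$. Let $\CP'$ be the set of $q\in\CP$ with $p^{k+1}\mid q+1$ for which $K[q]$ contains an extension $L_q/K$ of degree $p$ that is ramified at $q$ and split at every prime above $N$. We fix $L_q$ for each $q\in\CP'$. Let $\CN$ and $\CN'$ be the sets of squarefree products of primes in $\CP$ and $\CP'$ respectively.

For $q\in\CP$, the group $G_{K_q}$ acts trivially on $E[p^k]$, and
\[H^1(K_q,E[p])=\Hom(G_{K_q},E[p])=H^1_f(K_q)\oplus H^1_{tr}(K_q).\]
The \emph{finite} part $H^1_f$ consists of the unramified classes. The \emph{transverse} part $H^1_{tr}$ consists of the classes that vanish over the completion of $K[q]$. Each of $H^1_f(K_q)^\pm$ and $H^1_{tr}(K_q)^\pm$ is a line. The local Tate pairing, formed with the Weil pairing, is symmetric and $\tau$-invariant. It makes $H^1(K_q,E[p])^+$ and $H^1(K_q,E[p])^-$ into orthogonal hyperbolic planes, whose isotropic lines are the finite and the transverse ones. See \cite[\S8]{Gr} and \cite[\S1.1]{Ho}.

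\begin{lem}\label{cheb}
Let $V\subset H^1(K,E[p])$ be a finite $\tau$-stable subspace, and let $f^\pm:V^\pm\ra\BF_p$ be linear forms. There are infinitely many $q\in\CP'$ such that, for suitable generators $e_q^\pm$ of $H^1_f(K_q)^\pm$,
\[\loc_q\xi=f^\pm(\xi)\,e_q^\pm\quad\textrm{for all }\xi\in V^\pm.\]
\end{lem}
\begin{proof}
Let $U\subset K^\times/K^{\times p}$ be the finite group of classes whose valuations are divisible by $p$ at all primes not above $N$. Put $\Omega_0=K(E[p^{k+1}])$ and $\Omega=\Omega_0(U^{1/p})$. A suitable power of a lift of the scalar in Lemma \ref{image} is a scalar in $\Gal(\Omega_0/K)$ that is nontrivial modulo $p$. Hence $H^1(\Omega_0/K,E[p])=0$. The module $\Gal(\Omega/\Omega_0)\subset\Hom(U,\mu_p)$ has no quotient isomorphic to $E[p]$. Therefore $H^1(\Omega/K,E[p])=0$, and $V$ injects into $\Hom(G_\Omega,E[p])$. By absolute irreducibility, the evaluation map $G_\Omega\ra\Hom(V,E[p])$ is surjective.

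Choose generators $e^\pm$ of $E[p]^\pm$, and $g\in G_\Omega$ with $\xi(g)=f^\pm(\xi)e^\pm$ for $\xi\in V^\pm$. Then
\[\xi((\tau g)^2)=\pm\tau\xi(g)+\xi(g)=2f^\pm(\xi)e^\pm.\]
Let $q$ be a large prime with Frobenius $\tau g$ in the extension of $\Omega$ cut out by $V$, which is Galois over $\BQ$. Then $q\in\CP$, we have $p^{k+1}\mid q+1$, and $\loc_q$ has the required form.

It remains to construct $L_q$. Let $C$ be the Galois group of the maximal elementary abelian $p$-extension of $K$ which is unramified outside $q$ and split above $N$. By class field theory, the kernel of $(\CO_K/q)^\times\otimes\BF_p\ra C$ is the image of $U$. This image is trivial, because $q\CO_K$ splits completely in $\Omega$. So the inertia subgroup of $C$ has order $p$, and $\tau$ acts on it by $q\equiv-1$. Take a character of $C$ which is trivial on $C^+$ and nontrivial on inertia. It has odd order and is inverted by $\tau$, so it is a ring class character of conductor $q$. It cuts out $L_q$.
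\end{proof}

\subsection{Lowering the Selmer rank}
For $c\in\CN$, let $\Sel(c)\subset H^1(K,E[p])$ be the group of classes that are transverse at the primes dividing $c$ and lie in the local Kummer image elsewhere, as in \cite{MR04,Ho}. For a finite set $Q\subset\CP$, let $\Sel^Q(c)$ be the group obtained by dropping the conditions at $Q$. All the local conditions are self-dual, so Poitou--Tate duality gives
\begin{equation}\label{PT}
\textrm{the image of $\Sel^Q(c)^\pm$ in $\bigoplus_{q\in Q}H^1(K_q,E[p])^\pm$ is Lagrangian.}
\end{equation}
In particular this image has dimension $|Q|$. Put
\[d^\pm(c)=\dim\Sel(c)^\pm,\qquad \Phi(c)=d^+(c)^2+d^-(c)^2.\]

\begin{prop}\label{design}
Let $c\in\CN$ and $s\geq1$. There are distinct primes $q_1,\dots,q_s\in\CP'$, not dividing $c$, with the following property. If $I\subset\{1,\dots,s\}$ has odd cardinality and $q_I=\prod_{i\in I}q_i$, then
\[d^\pm(cq_I)\leq|d^\pm(c)-1|.\]
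Consequently $\Phi(cq_I)<\Phi(c)$ if $\dim\Sel(c)\geq2$.
\end{prop}
\begin{proof}
Lemma \ref{cheb} allows us to treat both signs at once, so we describe the construction for one sign $\epsilon$. On $H^1(K_{q_i},E[p])^\epsilon$ we use coordinates $(\alpha_i,\beta_i)$ in which the pairing is $\alpha_i\alpha_i'-\beta_i\beta_i'$, the finite line is $\beta_i=\alpha_i$, and the transverse line is $\beta_i=-\alpha_i$. Any given generator of the finite line can be taken as $(1,1)$. Put $\eta=1$ if $d^\epsilon(c)>0$, and $\eta=-1$ otherwise.

Let $V_j=\Sel^{\{q_1,\dots,q_j\}}(c)^\epsilon$. We choose the primes inductively so that the image of $V_j$ at $q_1,\dots,q_j$ is the Lagrangian
\[W_j=\{\beta_1=\eta\alpha_j,\quad \beta_{i+1}=\alpha_i\ \ (1\leq i<j)\}.\]
For $j=1$, the image is an isotropic line by (\ref{PT}). If $\eta=1$, choose $q_1$ with $\loc_{q_1}\neq0$ on $\Sel(c)^\epsilon$. The image is then the finite line. If $\eta=-1$, the image cannot be the finite line, since that would give $V_1=\Sel(c)^\epsilon=0$. In both cases the image is $W_1$.

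Given $q_1,\dots,q_j$, choose $q_{j+1}$ and its coordinates by Lemma \ref{cheb} so that $\alpha_{j+1}=\beta_{j+1}=\alpha_j$ on $V_j$. The image $W'$ of $V_j$ at $q_1,\dots,q_{j+1}$ is isotropic of dimension $j$. As $W'^\perp/W'$ is a nondegenerate plane, at most two Lagrangians contain $W'$. These are $W_j\oplus H^1_f(K_{q_{j+1}})^\epsilon$ and $W_{j+1}$. If the image of $V_{j+1}$ were the first one, then $V_{j+1}=V_j$, whose image $W'$ is too small. This completes the induction.

Now let $|I|$ be odd and $\xi\in\Sel(cq_I)^\epsilon\subset V_s$. Its coordinates satisfy $\alpha_i=-\beta_i$ for $i\in I$ and $\alpha_i=\beta_i$ otherwise. By the equations of $W_s$, they are all determined by $\beta_1$, and
\[\beta_1=\eta\alpha_s=\eta(-1)^{|I|}\beta_1=-\eta\beta_1.\]
If $\eta=1$, all the coordinates vanish. Then $\xi$ lies in the kernel of $\loc_{q_1}$ on $\Sel(c)^\epsilon$, which has dimension $d^\epsilon(c)-1$. If $\eta=-1$, the kernel of $\xi\mapsto\beta_1$ lies in $\Sel(c)^\epsilon=0$, so $d^\epsilon(cq_I)\leq1$. Finally,
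\[\Phi(cq_I)\leq\Phi(c)-2(\dim\Sel(c)-1).\qedhere\]
\end{proof}

Repeated use of the case $s=1$ gives the following.
\begin{coro}\label{core}
Every $c\in\CN$ has a multiple $c'\in\CN$ with $\dim\Sel(c')\leq1$.
\end{coro}

\section{Heegner Points}
\subsection{Derived classes over elementary abelian extensions}\label{classes}
Fix an ideal $\fN$ with $\CO_K/\fN\simeq\BZ/N\BZ$. For $c\in\CN$, let $y_c\in E(K[c])$ be the image under $\varphi$ of the point $\BC/\CO_c\ra\BC/(\fN\cap\CO_c)^{-1}$. We have $\Gal(K[c]/K[1])=\prod_{q\mid c}G_q$, where $G_q$ is the inertia group at $q$ and is cyclic of order $q+1$. Fix a generator $\sigma_q$ and put $\Tr_q=\sum_{\sigma\in G_q}\sigma$. For $q\in\CP$ with $q\nmid c$, the prime $q\CO_K$ splits completely in $K[c]$, and by \cite[Proposition 3.7]{Gr},
\begin{equation}\label{relations}
\Tr_q\,y_{cq}=a_qy_c,\qquad y_{cq}\equiv\Fr_q(y_c)\quad\textrm{modulo every prime above $q$}.
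\end{equation}
Here $\Fr_q$ is the $q$-power Frobenius. The congruence underlies Kolyvagin's method. Congruences of this kind are also used in \cite{DV,SSY} to show that certain partial traces of Heegner points have infinite order.

For $q\in\CP$, Kolyvagin's operator $D_q=\sum_{i=0}^q i\sigma_q^i$ satisfies $(\sigma_q-1)D_q=q+1-\Tr_q$. For $q\in\CP'$ we introduce
\[D_q'=\sum_{i=0}^q\lfloor i/p\rfloor\sigma_q^i,\qquad T_q=\sum_{\sigma\in G_q^p}\sigma,\qquad \nu_q=1+\sigma_q+\cdots+\sigma_q^{p-1}.\]
A direct calculation gives
\begin{equation}\label{telescope}
(\sigma_q-1)D_q'=\frac{q+1}{p}-T_q,\qquad \nu_qT_q=\Tr_q.
\end{equation}
Let $m\in\CN$ and $b\in\CN'$ be coprime. Define $D_m$, $D_b'$ and $\nu_b$ as products over the prime factors, and put $t_b=\prod_{q\mid b}(\sigma_q-1)$. Let $L_b$ be the compositum of the $L_q$ for $q\mid b$. The elements $\sigma_q$ form a basis of $\Gamma_b=\Gal(L_b/K)$, and $L_b\cap K[1]=K$. Choose $S\subset\Gal(K[mb]/L_b)$ mapping bijectively onto $\Gal(K[1]/K)$, and put
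\[P_{m,b}=\sum_{\gamma\in S}\gamma D_mD_b'\,y_{mb}.\]

Let $\CH\subset E(K[mb])$ be the group generated by the conjugates over $K$ of the $y_c$ with $c\mid mb$. By (\ref{relations}) and (\ref{telescope}), the class of $D_mD_b'y_{mb}$ in $\CH/p^k\CH$ is fixed by $\sigma_q$ for $q\mid m$ and by $\sigma_q^p$ for $q\mid b$. Hence the class of $P_{m,b}$ is independent of $S$ and is fixed by $\Gal(K[mb]/L_b)$. By Lemma \ref{image}, its Kummer class is the restriction of a unique class
\[\kappa_m(b)\in H^1(L_b,E[p^k]).\]
For $b=1$ this is Kolyvagin's class $\kappa_m$. Let $r\in\BZ[\Gamma_b]$, let $\tilde r$ be a lift to $\BZ[G_K]$, and put $P=\tilde rP_{m,b}$. As in \cite[\S4]{Gr}, the class $r\kappa_m(b)$ is represented by the cocycle
\begin{equation}\label{cocycle}
g\mapsto(g-1)R-\frac{(g-1)P}{p^k}.
\end{equation}
Here $p^kR=P$, and the last term is the unique $p^k$-th root in $E(K[mb])$, which lies in $\CH$.

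\begin{prop}\label{norm}
\begin{itemize}
\item[1.] Up to sign, $t_b\kappa_1(b)$ is the Kummer class of $\Tr_{K[b]/L_b}\,y_b$.
\item[2.] If $b=b'b''$, then $\nu_{b''}\kappa_m(b)=\res_{L_b}\kappa_{mb''}(b')$.
\end{itemize}
\end{prop}
\begin{proof}
Since $p^k$ divides $(q+1)/p$, the first assertion follows from (\ref{telescope}). For the second, (\ref{telescope}) shows that $\sigma_q-1$ kills $\nu_qD_q'-D_q$ in $(\BZ/p^k\BZ)[G_q]$. This element is therefore a multiple of $\Tr_q$, and $\Tr_q\,y_{mb}\in p^k\CH$. So the two classes agree over $K[mb]$, and restriction is injective by Lemma \ref{image}.
\end{proof}

Let $\fm_b\subset\BZ[\Gamma_b]$ be the ideal generated by $p$ and the augmentation ideal. By Lemma \ref{image}, the subgroup of $H^1(L_b,E[p^k])$ killed by $\fm_b$ is identified with $H^1(K,E[p])$.

\begin{prop}\label{local}
Let $b\in\CN'$ and $r\in\BZ[\Gamma_b]$. Suppose that $\fm_b$ kills $\xi_m=r\kappa_m(b)$ for every $m\in\CN$ prime to $b$, and view $\xi_m$ in $H^1(K,E[p])$.
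\begin{itemize}
\item[1.] We have $\xi_m\in\Sel(mb)$.
\item[2.] If $q\in\CP$ and $q\nmid mb$, then $\loc_q\xi_m^\pm=0$ if and only if $\loc_q\xi_{mq}^\mp=0$.
\end{itemize}
\end{prop}
\begin{proof}
We adapt the arguments of \cite[Proposition 6.2]{Gr}. Put $P=\tilde rP_{m,b}$. Let $v$ be a finite place of $K$ and $w$ a place of $\ov\BQ$ above it.

Suppose $v\nmid Nmb$. The image of $\xi_m$ in $H^1(K_v,E)$ vanishes over the unramified extension $K[mb]_w$. It is therefore zero, because $E$ has good reduction at $v$.

Suppose $v\mid N$. Then $L_{b,w}=K_v$. By (\ref{cocycle}), the image of $\xi_m$ in $H^1(K_v,E)$ comes from a cocycle on the unramified group $\Gal(K[mb]_w/K_v)$ with values in $\CH$. By \cite[III.3.1]{GZ}, as used in the proof of \cite[Proposition 6.2]{Gr}, we have
\[\CH\subset E^0(K[mb]_w)+E(\BQ)_\tor,\]
where $E^0$ is the identity component of the N\'eron model. The order of $E(\BQ)_\tor$ is prime to $p$, and $E^0$ has no unramified cohomology. So the image is again zero.

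Suppose $v=q$ divides $mb$. Then $G_q$ acts trivially on reductions modulo $w$. The augmentation of $D_q$ is $q(q+1)/2$, and that of $D_q'$ is $pu(u-1)/2$ with $u=(q+1)/p$. Both are divisible by $p^k$. Since the kernel of reduction is pro-$q$, we get $P\in p^kE(K[mb]_w)$. As $K[mb]_w=K[q]_w$, the homomorphism $\loc_q\xi_m$ is transverse. This proves the first assertion.

For the second, let $w$ lie above $q$. Write $\Fr$ both for a Frobenius element of $G_\BQ$ at $w$ and for the Frobenius of the reduced curve. We identify $E[p^k]$ with its reduction, and denote reductions by a bar. Since $\Fr^2$ fixes $P$ and $\Fr^2-1=a_q\Fr-(q+1)$ on the reduced curve, (\ref{cocycle}) gives
\[\xi_m(\Fr^2)=\left(\frac{a_q}{p^k}\Fr-\frac{q+1}{p^k}\right)\ov P.\]
With compatible choices of $S$, write $\tilde rP_{mq,b}=D_qP'$, where $P'$ is defined like $P$ with $y_{mbq}$ in place of $y_{mb}$. By (\ref{relations}), we have $(\sigma_q-1)D_qP'=(q+1)P'-a_qP$ and $\ov{P'}=\Fr\,\ov P$. Let $g$ be an element of inertia at $w$ that lifts $\sigma_q$. The first term of (\ref{cocycle}) reduces to zero, so
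\[\xi_{mq}(g)=\left(\frac{a_q}{p^k}-\frac{q+1}{p^k}\Fr\right)\ov P=\Fr\,\xi_m(\Fr^2).\]
A finite class is determined by its value at $\Fr^2$, and a transverse class by its value at $g$. Conjugation by $\Fr$ fixes $\Fr^2$ and acts by $q\equiv-1\pmod p$ on tame inertia. Hence $\xi_m^\pm(\Fr^2)$ and $\xi_{mq}^\mp(g)$ lie in the $\pm1$-eigenspace of $\Fr$. Projecting the last equation to this eigenspace completes the proof.
\end{proof}

\subsection{Nontriviality of Heegner points}
The next proposition is a form of the rigidity of Kolyvagin systems \cite{MR04}. Its proof uses Kolyvagin's device of exchanging one auxiliary prime for another (see \cite{Ko,Mc,Zh}).

\begin{prop}\label{rigid}
Let $b\in\CN'$ and $r\in\BZ[\Gamma_b]$, and suppose $r\kappa_m(b)\neq0$ for some $m$. Then $r\kappa_{m_0}(b)\neq0$ for every $m_0\in\CN$ prime to $b$ with $\dim\Sel(m_0b)\leq1$.
\end{prop}
\begin{proof}
The ideal $\fm_b$ is nilpotent in $(\BZ/p^k\BZ)[\Gamma_b]$. After replacing $r$ by a multiple, we may therefore assume that the classes $r\kappa_m(b)$ are all killed by $\fm_b$ and are not all zero. Choose signs $\epsilon_m$ with $\epsilon_{mq}=-\epsilon_m$ so that the components
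\[z_m=(r\kappa_m(b))^{\epsilon_m}\in\Sel(mb)^{\epsilon_m}\]
are not all zero. For $q\in\CP$ prime to $b$, write $m*q$ for $mq$ if $q\nmid m$, and for $m/q$ otherwise. By Proposition \ref{local},
\begin{equation}\label{edge}
\loc_qz_m=0\quad\Longleftrightarrow\quad\loc_qz_{m*q}=0.
\end{equation}

Let $\Delta(m)$ be the set of primes dividing exactly one of $m$ and $m_0$. Call $m$ minimal if $z_m\neq0$ and $|\Delta(m)|$ is least subject to this. If $m$ is minimal, then (\ref{edge}) shows that $z_m$ is locally trivial at every prime of $\Delta(m)$. Hence $z_m$ lies in $\Sel(m_0b)$ and generates it.

Let $m$ be minimal, and suppose there is a prime $q_0\in\Delta(m)$. By (\ref{PT}), there is a nonzero class $u\in\Sel^{\{q_0\}}(mb)^{-\epsilon_m}$. By Lemma \ref{cheb}, there is $q\in\CP$ prime to $mm_0b$ with $\loc_qz_m\neq0$ and $\loc_qu\neq0$. Then $\loc_qz_{mq}$ and $\loc_qu$ generate the transverse and the finite line of the same hyperbolic plane, so they pair nontrivially. At every place other than $q$ and $q_0$, these two classes satisfy the same isotropic condition. Global reciprocity gives $\loc_{q_0}z_{mq}\neq0$.

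By (\ref{edge}), we have $z_{m'}\neq0$ for $m'=(mq)*q_0$. The set $\Delta(m')$ is obtained from $\Delta(m)$ by replacing $q_0$ with $q$, so $m'$ is also minimal. Thus $z_{m'}$ generates $\Sel(m_0b)$ and is trivial at $q$. This contradicts $\loc_qz_m\neq0$. Therefore $m=m_0$.
\end{proof}

The following observation is familiar from Smolensky's work on the parity function \cite{Sm}.

\begin{lem}\label{parity}
Let $A$ be a $\BZ[1/2]$-module, and let $\Psi:\{0,1\}^{2k-1}\ra A$ be given by a polynomial of degree less than $k$. If $\Psi(\delta)=0$ whenever $\sum_i\delta_i$ is odd, then $\Psi=0$.
\end{lem}
\begin{proof}
Put $u_i=1-2\delta_i$ and $u_J=\prod_{i\in J}u_i$. Every $A$-valued function has a unique expansion $\sum_Ju_J\Psi_J$ with $\Psi_J\in A$. That of $\Psi$ involves only sets with $|J|<k$. By hypothesis $\Psi=u_1\cdots u_{2k-1}\Psi$, and the expansion of the right side involves only sets with $|J|\geq k$.
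\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Choose $k$ so that some $\kappa_m\in H^1(K,E[p^k])$ is nonzero. Call $b\in\CN'$ admissible if $t_b\kappa_m(b)\neq0$ for some $m$. Then $1$ is admissible. Take an admissible $b$ with $\Phi(b)$ least. We claim that $\dim\Sel(b)\leq1$.

Suppose not. Choose $q_1,\dots,q_{2k-1}$ by Proposition \ref{design} with $c=b$, and let $b'$ be their product. By Corollary \ref{core}, there is $m\in\CN$ prime to $bb'$ with $\dim\Sel(mb'b)\leq1$. Proposition \ref{rigid} gives $t_b\kappa_{mb'}(b)\neq0$. For $\delta\in\{0,1\}^{2k-1}$ put
\[\Psi(\delta)=\prod_{i=1}^{2k-1}(\nu_{q_i}-p\delta_i)\cdot t_b\kappa_m(bb')\in H^1(L_{bb'},E[p^k]).\]
This is a polynomial in $\delta$ of degree less than $k$, because $p^k$ kills the cohomology group. By Proposition \ref{norm} and the injectivity of restriction,
\[\Psi(0)=\res\left(t_b\kappa_{mb'}(b)\right)\neq0.\]
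By Lemma \ref{parity}, we have $\Psi(\delta)\neq0$ for some $\delta$ whose support $I$ has odd cardinality. Now $\nu_q-p$ is a multiple of $\sigma_q-1$. Hence $\Psi(\delta)$ is a $\BZ[\Gamma_{bb'}]$-multiple of
\[t_{bq_I}\,\nu_{b'/q_I}\,\kappa_m(bb')=\res\left(t_{bq_I}\,\kappa_{mb'/q_I}(bq_I)\right).\]
So $bq_I$ is admissible, while $\Phi(bq_I)<\Phi(b)$. This contradiction proves the claim.

Proposition \ref{rigid} with $m_0=1$ now gives $t_b\kappa_1(b)\neq0$. By Proposition \ref{norm}, the point $\Tr_{K[b]/L_b}\,y_b$ does not lie in $p^kE(L_b)$. Since $E(L_b)[p]=0$, it has infinite order. Its component at some character of $\Gamma_b$ is therefore nonzero, and this character is active.
\end{proof}

\section{Characters of Prescribed Order}
\subsection{Raising the order}
We now pass from one active character to others. The case $w=0$ of the next proposition is the analogue for Heegner points of the method of Kriz and Nordentoft \cite{KN}. We also need Euler factors that are not units, and we handle them with higher differences.

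\begin{prop}\label{raise}
Let $\chi$ be active, let $\ell$ be a prime and let $e\geq1$. Fix an embedding $\ov\BQ\subset\ov\BQ_\ell$, and normalize the valuation by $v(1-\zeta)=1$, where $\zeta$ has order $\ell^e$. Suppose that some $g\in G_{K(\mu_{\ell^e})}$ satisfies
\[w:=v\left(\tr\rho_\ell(g)-\chi(g)-\chi(g)^{-1}\right)<\frac{\ell^e-1}{h}.\]
Then, for every integer $B\geq1$, there is a ring class character $\psi\neq1$ of conductor prime to $B$ such that $\psi^{\ell^e}=1$, every nontrivial power of $\psi$ is ramified, and $\chi\psi$ is active. If $w=0$, then $\psi$ can be taken of order $\ell^e$.
\end{prop}
\begin{proof}
Let $x$ be a CM point of conductor $c$ with $P(x,\chi)\neq0$. By the Chebotarev density theorem, there are infinitely many split primes $q=\fq\ov\fq$, not dividing $BcN\ell$, such that $q\equiv1\pmod{\ell^e}$ and
\[\lambda_q=a_q-\chi(\fq)-\chi(\fq)^{-1}\]
has valuation $w$. For squarefree products $m$ of such primes, there are CM points $x_m$ of conductor $cm$, with $x_1=x$, satisfying the usual norm relations (see \cite[\S6]{CV} or \cite[\S4]{Ne})
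\begin{equation}\label{split}
\Tr_{K[cmq]/K[cm]}\varphi(x_{mq})=(a_q-\Fr_\fq-\Fr_\fq^{-1})\varphi(x_m).
\end{equation}

For each such $q$, the inertia group $G_q$ is cyclic of order $q-1$. Choose a character $\theta_q$ of $\Gal(K[q]/K)$ whose restriction to $G_q$ has order $\ell^e$. Then $\theta_q^{\ell^e}$ is a class group character, and after passing to an infinite subset of the primes we may assume that it is independent of $q$. Divide the primes into blocks of size $h$, and let $\psi_i$ be the product of the $\theta_q$ over the $i$-th block. Then $\psi_i^{\ell^e}=1$, and $\psi_i$ has order $\ell^e$ on the inertia group at each prime of its block.

Put $r=\lfloor hw\rfloor+1$, so that $hw<r<\ell^e$. Let $m$ be the product of the primes in the first $s$ blocks. For $J=(j_i)\in\{0,\dots,r\}^s$, put $\psi^J=\prod_i\psi_i^{j_i}$. If $J\neq0$, then $\psi^J\neq1$ and all its nontrivial powers are ramified. If moreover $w=0$, then $r=1$ and $\psi^J$ has order $\ell^e$. It remains to show that, for $s$ large, $P(x_m,\chi\psi^J)\neq0$ for some $J\neq0$.

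Let $\CO$ be the ring of integers of $\BQ_\ell(\chi,\zeta)$, and put $\Lambda_m=(E(K[cm])/\tor)\otimes\CO$. Expanding $\prod_i(1-\psi_i(\sigma)^{-1})^r$, we get
\[\sum_J\prod_{i=1}^s(-1)^{j_i}\binom{r}{j_i}\cdot P(x_m,\chi\psi^J)\in(1-\zeta)^{rs}\Lambda_m.\]
By (\ref{split}), the term $J=0$ is $\prod_{q\mid m}\lambda_q\cdot P(x,\chi)$. Suppose that all other terms vanish. Then $P(x,\chi)\in\pi\Lambda_m$ for some $\pi\in\CO$ with $v(\pi)=s(r-hw)$.

Let $K[\infty]$ be the union of all ring class fields. An inert prime $q'$ has residue field $\BF_{q'^2}$ in $K[\infty]$. Reduction at two such primes shows that $E(K[\infty])_\tor$ is finite, say of order $t$. If a point $R\in E(K[cm])$ has a nonzero integer multiple in $E(K[c])$, then $\sigma R-R$ is torsion for all $\sigma\in G_{K[c]}$, so $tR\in E(K[c])$. Thus $t$ kills the torsion of $\Lambda_m/\Lambda_1$, and $tP(x,\chi)\in\pi\Lambda_1$. This is impossible for $s$ large.
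\end{proof}

We always take $B$ divisible by the conductor of $\chi$. Then the order of $\chi\psi$ is the least common multiple of the orders of $\chi$ and $\psi$. Indeed, if $(\chi\psi)^j=1$, then $\psi^j$ is unramified and hence trivial.

\subsection{Proof of the main theorem}
We quote three results. The first combines the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ} with Nekov\'a\v{r}'s extension of Kolyvagin's theorem \cite[Theorem 3.2]{Ne}.

\begin{thm}\label{GZK}
If $\chi$ is active, then $L(E/K,\chi,s)$ has a simple zero at $s=1$. If moreover $E$ has no CM, then assertions 2 and 3 of Theorem \ref{main} hold for $\chi$.
\end{thm}

The second is the theorem of Cornut and Vatsal \cite[Theorem 4.1]{CV}, applied to the trivial character of the torsion subgroup of $\Gal(K[p^\infty]/K)$. It allows $p$ to divide $ND$.

\begin{thm}\label{vertical}
Let $p$ be any prime and let $K_\infty/K$ be the anticyclotomic $\BZ_p$-extension. For every sufficiently large $e$, some character of $\Gal(K_\infty/K)$ of order $p^e$ is active.
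\end{thm}

The third consists of two extensions of W.~Zhang's theorem \cite{Zh}.

\begin{thm}\label{known}
Kolyvagin's conjecture holds at a prime $p\nmid6ND$ in each of the following cases.
\begin{itemize}
\item[1.] \emph{(Sweeting \cite[Theorem A]{Sw})} The curve $E$ has a prime of multiplicative reduction, and $\rho_p(G_\BQ)=\GL_2(\BZ_p)$.
\item[2.] \emph{(Burungale--Castella--Grossi--Skinner \cite[Theorem A]{BCGS})} The prime $p$ is ordinary for $E$ and split in $K$, the module $E[p]$ is irreducible, and $D$ is odd.
\end{itemize}
\end{thm}

Let $\Sigma$ be the set of odd primes $p\nmid D$ such that $E[p]$ is irreducible and Kolyvagin's conjecture holds at $p$.

\begin{prop}\label{orders}
For every prime $p$ there is an integer $e(p)\geq1$, equal to $1$ if $p\in\Sigma$, with the following property. If $p^{e(p)}\mid n$, then there are infinitely many active characters of order $n$.
\end{prop}
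\begin{proof}
Let $p^e$ be the exact power of $p$ dividing $n$, and let $B$ be any multiple of $Nn$. We first find an active character $\chi_1$ of order $p^e$ which is ramified at a prime $\fq\nmid B$.

Suppose $p\in\Sigma$. Theorem \ref{descent} gives an active $\chi$ with $\chi^p=1$. Let $g_0\in G_K$ lift the element in the second assertion of Lemma \ref{image}, and put $g=g_0^{p^{e-1}}$. Then $g$ fixes $\mu_{p^e}$. It acts on $E[p]$ as a nontrivial semisimple element of determinant $1$, so $\tr\rho_p(g)\not\equiv2\pmod p$. Proposition \ref{raise} applies with $\ell=p$ and $w=0$, and we take $\chi_1=\chi\psi$.

Now let $p$ be arbitrary. The field $K_\infty$ is not contained in a finite extension of $K(\mu_{p^\infty})$. So there is $g\in G_K$, acting trivially on $E[p]$ and $\mu_{p^\infty}$, whose image in $\Gal(K_\infty/K)\simeq\BZ_p$ generates $p^j\BZ_p$ for some $j\geq0$. Let $e$ be large, and let $\chi$ be the character of order $p^e$ in Theorem \ref{vertical}. In the notation of Proposition \ref{raise},
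\[v\left(2-\chi(g)-\chi(g)^{-1}\right)=2p^j,\qquad v\left(\tr\rho_p(g)-2\right)\geq v(p)=p^{e-1}(p-1).\]
Hence there is $e(p)$ such that $w=2p^j<(p^e-1)/h$ for all $e\geq e(p)$. Again we take $\chi_1=\chi\psi$.

Choose $g_1$ in the inertia group at $\fq$ with $\chi_1(g_1)\neq1$. Let $\ell\neq p$ be a prime dividing $n$. Then $g_1$ acts trivially on $E[\ell^\infty]$ and $\mu_{\ell^\infty}$, and
\[\tr\rho_\ell(g_1)-\chi_1(g_1)-\chi_1(g_1)^{-1}=(1-\chi_1(g_1))(1-\chi_1(g_1)^{-1})\]
is an $\ell$-adic unit. By Proposition \ref{raise}, we can multiply $\chi_1$ by a character unramified at $\fq$, whose order is the exact power of $\ell$ dividing $n$, and keep it active. This does not change the value at $g_1$, so we can treat each $\ell$ in turn. We obtain an active character of order $n$ which is ramified at a prime not dividing $B$. Since $B$ is arbitrary, there are infinitely many.
\end{proof}

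\begin{proof}[Proof of the Main Theorem \ref{main}]
A curve with a multiplicative prime has no CM. By Serre's open image theorem \cite{Se} and the first case of Theorem \ref{known}, the set $\Sigma$ contains all but finitely many primes. By Proposition \ref{orders}, there are infinitely many active characters of order $n$ unless $n$ divides
\[\prod_{p\notin\Sigma}p^{e(p)-1}.\]
The theorem now follows from Theorem \ref{GZK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Choose $K$ with $D<-4$ in which every prime dividing $2Np$ splits. Then $p\in\Sigma$ by the second case of Theorem \ref{known}, and Proposition \ref{orders} gives infinitely many active $\chi$ of order $n$. The nonzero vector $P(x,\chi)$ lies in the $\chi$-eigenspace of $E(M_\chi)\otimes\BC$, so $E$ gains rank in $M_\chi$. The zero is simple by Theorem \ref{GZK}.
\end{proof}

\subsection{The Birch and Swinnerton-Dyer conjecture in prime degree}
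When $n$ is prime, the growth of the rank is determined completely.

\begin{coro}
Suppose $E$ has a prime of multiplicative reduction. For all but finitely many primes $p$, there are infinitely many number fields $F$ of degree $p$ such that
\[\rk E(F)-\rk E(\BQ)=\ord_{s=1}L(E/F,s)-\ord_{s=1}L(E/\BQ,s)=\frac{p-1}{2}\]
and the corestriction $\Sha(E/F)\ra\Sha(E/\BQ)$ has finite kernel.
\end{coro}
\begin{proof}
Let $p$ be large, let $\chi$ be an active character of order $p$, and let $F$ be a subfield of degree $p$ of $M=M_\chi$. The nontrivial powers of $\chi$ are conjugate under $\mathrm{Aut}(\BC)$, so they are all active. The permutation representation of $F$ is
\[\mathbf 1\oplus\bigoplus_{j=1}^{(p-1)/2}\mathrm{Ind}_K^\BQ\chi^j.\]
Both rank formulae therefore follow from Theorem \ref{GZK}.

Let $X\subset\Sha(E/M)$ be the kernel of $\sum_{\sigma\in\Gal(M/K)}\sigma$. The map $\xi\mapsto\sum_\sigma\sigma\xi\otimes\chi(\sigma)^{-1}$ sends $X$ to the finite $\chi$-eigenspace of $\Sha(E/M)\otimes\BZ[\chi]$. Its kernel consists of invariant elements of $X$, so it lies in the finite group $\Sha(E/M)[p]$. Hence $X$ is finite. Restriction to $M$ maps the kernel of the corestriction into $X$, with kernel contained in the finite group $\Sha(E/F)[2]$.
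\end{proof}

Thus, for these fields $F$, the rank part of the BSD conjecture holds over $F$ if and only if it holds over $\BQ$, and the same is true of the finiteness of the Shafarevich--Tate group.

\end{document}
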